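\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\sm}{\mathrm{sm}}

\title{Randomly folded polygons move like Brownian particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a plane polygon with $n\ge 5$ sides, not all of the same length, and fold it repeatedly at randomly chosen vertices. We prove that, for a random initial shape, its position converges under diffusive scaling to an isotropic Brownian motion with positive diffusion constant, and that the motion is recurrent. This determines the limit law in the problem of Cantat and Dujardin on the drift of folded pentagons. The key property is the strong ergodicity of the folding group, which we prove with no genericity assumption on the lengths. For pentagons with generic lengths we obtain a spectral gap, and as an application the Brownian limit for almost every fixed initial pentagon.
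\end{abstract}
\maketitle

\section{Introduction}

Let $\ell=(\ell_1,\dots,\ell_n)$ be positive numbers with $2\max\ell_i<\sum\ell_i$, and let $p=(p_1,\dots,p_n)\in\bb{C}^n$ be a polygon whose edges $z_i=p_{i+1}-p_i$ have lengths $\ell_i$. Indices are taken modulo $n$, and self-intersections are allowed. The \emph{folding} $\sigma_i$ reflects the vertex $p_{i+1}$ in the line through its two neighbours. It preserves $\ell$. We call $\ell$ \emph{nondegenerate} if no sum $\pm\ell_1\pm\dots\pm\ell_n$ vanishes.

For $n=4$ the subject is classical.

\begin{thm}(Darboux \cite{darboux})
Fold a quadrilateral with nondegenerate side lengths alternately at two adjacent vertices. If the process is periodic, then it is periodic for every quadrilateral with the same side lengths.
\end{thm}

The motion of folded quadrilaterals in the plane was analysed by Benoist and Hulin \cite{BH}. For $n=5$ the dynamics is no longer integrable. Cantat and Dujardin \cite{CD} studied this case by regarding the shapes of pentagons as real points of a $K3$ surface, and obtained ergodicity for generic lengths. They also considered how a randomly folded pentagon travels in the plane. Its speed is zero by the ergodic theorem, and experiments suggest a diffusive behaviour. As far as we know, the limit law has remained open.

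We fix probabilities $q_1,\dots,q_n>0$, and at each step we apply $\sigma_i$ with probability $q_i$, independently of the past. Let $b_N$ be the barycentre of the vertices after $N$ steps. The edge vectors $z=(z_1,\dots,z_n)$ range over a compact space $P$, which carries a natural finite invariant measure $\mu$ (Section \ref{spaces}). We prove the following.

\begin{thm}(Theorem \ref{main})\label{intro1}
Let $n\ge5$ and suppose that the $\ell_i$ are not all equal. There is a function $D\colon P\to(0,\infty)$ with finitely many values, constant if $\ell$ is nondegenerate, with the following properties.
\begin{enumerate}
\item If the law of the initial edge vectors $z$ is absolutely continuous with respect to $\mu$, then $(b_{\lfloor Nt\rfloor}-b_0)/\sqrt{ND(z)}$ converges in law, as a process in $t\ge0$, to the standard planar Brownian motion.
\item For almost every initial polygon $p$, almost surely, the folded polygon visits infinitely often every neighbourhood of every rotated and translated copy of $p$.
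\end{enumerate}
\end{thm}

The essential assertion is that $D$ is \emph{positive}. The general theory of reversible Markov chains \cite{KV,DFGW} gives a Brownian limit, but allows it to be zero. This can happen for rules very close to folding. If the vertex is reflected in the perpendicular bisector of its two neighbours instead, then a certain centre of the polygon is conserved \cite{adler}. For folding we have to exclude not only a conserved centre, but any sequence of approximately conserved ones.

We do this by looking at degenerate configurations. A chain of three edges lying on a line is fixed by the foldings, and the derivative at such a chain shows that Darboux's map has a nonconstant rotation number (Proposition \ref{twist}). Hence it shears the cotangent bundle of $P$. The shears prevent almost invariant functions from oscillating, which gives strong ergodicity (Proposition \ref{strong}). Approximately conserved centres then converge to a measurable conserved one, and we show that none exists.

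In the last section we refine this argument for pentagons.

\begin{thm}(Theorem \ref{gap})
Let $n=5$. For Lebesgue almost every $\ell$, the folding group has a spectral gap on $L^2(P,\mu)$, and the convergence in Theorem \ref{intro1} (1) holds for $\mu$-almost every fixed $z$.
\end{thm}

Several of our steps have models elsewhere. The passage from twists to flows follows Goldman \cite{goldman}. Twists are used to restrict invariant measures on a projectivized tangent bundle in \cite{CD2}, and pseudodifferential operators are used to prove essential spectral gaps for random diffeomorphisms in \cite{DD}. The relation between strong ergodicity and limits of coboundaries is due to Schmidt \cite{schmidt}.

Equilateral polygons are excluded because their foldings only permute the edge vectors. We have only a variational formula for $D$, and for a fixed initial polygon we prove the Brownian limit only in the case of generic pentagons.

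\section{Polygon spaces}\label{spaces}

In this section we set up the spaces and the measures. Throughout the paper $n\ge5$ and the $\ell_i$ are not all equal. For $u,v\in\bb{C}$ we write $\langle u,v\rangle=\mathrm{Re}(\bar uv)$ and $u\wedge v=\mathrm{Im}(\bar uv)$, and we call $u,v$ \emph{parallel} if $u\wedge v=0$. A configuration of edges is \emph{flat} if all of them are parallel.

Let $\bb{T}=\{z\in\bb{C}^n\mid |z_i|=\ell_i\}$, with coordinates $\theta_i=\arg z_i$, and let $\Sigma(z)=\sum z_i$. For $i\ne j$ let $s_{ij}$ be the involution which reflects $z_i$ and $z_j$ in the line $\bb{R}(z_i+z_j)$. If $\ell_i\ne\ell_j$, it is analytic on $\bb{T}$. If $\ell_i=\ell_j$, it exchanges $z_i$ and $z_j$, and we define it in this way also where $z_i+z_j=0$. In both cases it changes the sign of $\theta_j-\theta_i$ and adds a function of $\theta_j-\theta_i$ to $\theta_i$. Thus it has Jacobian $-1$. It preserves $\Sigma$ and commutes with rotations.

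We put $P=\Sigma^{-1}(0)$. The space of polygons is $\Pol=P\times\bb{C}$, where the second coordinate is the barycentre $b$. The foldings act by
\[
\sigma_i(z,b)=(s_{i,i+1}z,\ b+c_i(z)),
\]
where $c_i$ is bounded, equivariant under rotations, and satisfies $c_i\circ s_{i,i+1}=-c_i$. We denote by $\Gamma$ the group generated by the $\sigma_i$, and use the same letters for the action on $P$.

The nonflat points of $P$ are the regular points of $\Sigma$ on $P$. They form a $\Gamma$-invariant analytic manifold $P^{\sm}$ of dimension $n-2$, and $P^{\sm}=P$ if $\ell$ is nondegenerate. On $P^{\sm}$ we have the $\Gamma$-invariant smooth measure
\[
\mu=d\theta_1\cdots d\theta_n/d^2\Sigma .
\]
It is finite. Indeed, the image of the Haar measure under $\Sigma$ has Fourier transform $\prod J_0(\ell_i|\xi|)=O(|\xi|^{-5/2})$, hence a bounded density, and this density bounds the measure of every compact subset of $P^{\sm}$. The product $\lambda$ of $\mu$ and the Lebesgue measure is a $\Gamma$-invariant measure on $\Pol$.

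\begin{lem}\label{generic}
The set $P^\circ\subset P$ where no two edges are parallel has full measure. It has finitely many connected components, and each is invariant under rotations. For any three indices, $z_i+z_j+z_k$ defines a submersion $P^\circ\to\bb{C}$.
\end{lem}
\begin{proof}
The conormal space of $P^{\sm}$ in $\bb{T}$ consists of the forms $\sum(z_k\wedge u)d\theta_k$ with $u\in\bb{C}$. Suppose that $z_i$ and $z_j$ are parallel on an open subset. Then $d\theta_i-d\theta_j$ is such a form, so all the other edges are parallel to each other. These configurations depend on at most two parameters, whereas $n-2\ge3$. This proves the first assertion, by analyticity. The second holds because $P^\circ$ is semialgebraic and the rotation group is connected. The last holds because the three edges and the remaining edges both contain a nonparallel pair.
\end{proof}

\section{The twists}\label{twists}

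We first study two consecutive foldings on the three edges which they move. Then we return to polygons.\\

\noindent\textbf{Chains of three edges.}
Let $a,b,c>0$. Let $S$ be the space of triples $(z_1,z_2,z_3)$ of lengths $a,b,c$, modulo rotations. It is a torus with coordinates $x=\theta_2-\theta_1$ and $y=\theta_3-\theta_2$. The map $g=s_{23}s_{12}$ preserves $dx\wedge dy$ and the function $H=|z_1+z_2+z_3|^2$. Consider the vector field
\begin{equation}\label{V}
V_{123}=(z_2\wedge z_3)\,\partial_{\theta_1}+(z_3\wedge z_1)\,\partial_{\theta_2}+(z_1\wedge z_2)\,\partial_{\theta_3}.
\end{equation}
It preserves $z_1+z_2+z_3$, and on $S$ it induces $\frac12(H_y\partial_x-H_x\partial_y)$. So its flow $\varphi^t$ commutes with $g$.

The critical points of $H$ are its zeros, of which there are at most two, and the four flat chains. We describe a flat chain by its signed lengths $(m_1,m_2,m_3)$. The quadratic part of $H$ there is
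\[
-m_1m_2x^2-m_2m_3y^2-m_1m_3(x+y)^2
\]
in centred coordinates, with determinant $m_1m_2m_3(m_1+m_2+m_3)$. Thus every critical point is an isolated extremum or a nondegenerate saddle. There is at least one saddle, since $\chi(S)=0$.

Suppose that $m_1+m_2\ne0$ and $m_2+m_3\ne0$. Then the flat chain is fixed by $s_{12}$ and $s_{23}$, and their derivatives are
\[
(x,y)\mapsto\Bigl(-x,\ y+\frac{2m_1x}{m_1+m_2}\Bigr),\qquad
(x,y)\mapsto\Bigl(x+\frac{2m_3y}{m_2+m_3},\ -y\Bigr).
\]
Therefore $\mathrm{tr}\,Dg=4\kappa-2$, where
\begin{equation}\label{kappa}
\kappa=\frac{m_1m_3}{(m_1+m_2)(m_2+m_3)}=1-\frac{m_2(m_1+m_2+m_3)}{(m_1+m_2)(m_2+m_3)}.
\end{equation}

\begin{lem}\label{order}
Unless $a=b=c$, the map $g$ has infinite order on $S$.
\end{lem}
\begin{proof}
It suffices to find a flat chain with $\kappa\notin[0,1]$. If $b>c$, the chain $(a,b,-c)$ has $\kappa<0$, and the case $b>a$ is symmetric. If $b<a$ and $b<c$, the chain $(a,-b,c)$ has $\kappa>1$. Up to symmetry there remains the case $a=b<c$. Then $s_{12}$ is a transposition and $g^2=s_{23}s_{13}$. This is the map $g$ of the chain $(z_1,z_3,z_2)$, whose middle edge is the longest, so the first case applies.
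\end{proof}

The orbits of $\varphi^t$ are critical points, separatrices of saddles, and closed orbits. Let $\Omega\subset S$ be the open set formed by the closed orbits. By semialgebraicity, the number of orbits in a level of $H$ is bounded independently of the level and of $a,b,c$. We fix $k\ge1$ such that $g^k$ always maps every orbit to itself. On $\Omega$ we can write $g^k=\varphi^\tau$. If $\omega$ is the period of the orbit, the \emph{rotation number} $\alpha=\tau/\omega$ is an analytic map $\Omega\to\bb{R}/\bb{Z}$. Locally it is a function of $H$, and we denote its derivative by $\alpha'$.

\begin{prop}\label{twist}
Unless $a=b=c$, the rotation number is nonconstant on every component of $\Omega$. In particular, outside countably many levels of $H$, it is irrational and $\alpha'\ne0$.
\end{prop}
\begin{proof}
Let $U$ be a component. Its boundary is infinite, because a finite set does not disconnect $S$ and $U$ misses the separatrices. So the boundary contains a point $\zeta_0$ of a separatrix. We have $g^k\zeta_0=\varphi^{t}\zeta_0$ for some $t$. A flow box at $\zeta_0$ shows that $g^k\zeta=\varphi^{t+o(1)}\zeta$ as $\zeta\to\zeta_0$ in $U$. On the other hand $\omega(\zeta)\to\infty$, since the orbit of $\zeta_0$ is not closed. Hence $\alpha(\zeta)\to0$. If $\alpha$ were constant on $U$, then $g^k$ would be the identity on $U$, and on $S$ by analyticity. This contradicts Lemma \ref{order}.
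\end{proof}

A chain with $H\ne0$ is determined by its class in $S$ and its sum. So over $\Omega$ the identities $\varphi^\omega=\mathrm{id}$ and $g^k=\varphi^\tau$ hold for the chains themselves, and not only modulo rotations.\\

\noindent\textbf{Twists of polygons.}
Let $V_i$ be the vector field on $P^{\sm}\times\bb{C}$ which acts by (\ref{V}) on $z_i,z_{i+1},z_{i+2}$ and moves only the vertices $p_{i+1},p_{i+2}$. If the three lengths are not all equal, we call the triple $T=(i,i+1,i+2)$ \emph{admissible}, and we put $V_T=V_i$ and $h_T=(\sigma_{i+1}\sigma_i)^k$.

We need a substitute when the three lengths are equal. After a cyclic relabelling they lie in a maximal block $\ell_1=\dots=\ell_{r-1}\ne\ell_r$. The foldings $\sigma_1,\dots,\sigma_{r-2}$ fix $p_1$ and generate all permutations of $z_1,\dots,z_{r-1}$. We conjugate the data of the admissible triple $(r-2,r-1,r)$ by these permutations. This gives a field $V_T$ and an element $h_T\in\Gamma$ for each triple $T=(i,j,r)$ with $i<j<r$. They act on these three edges as above and fix $p_1$. We call these triples admissible, too.

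For any real linear form $L$ on $\bb{C}$ we have
\[
L(z_r)V_{ijm}=L(z_i)V_{jmr}-L(z_j)V_{imr}+L(z_m)V_{ijr},
\]
by expanding the determinant with rows $L(z)$, $\partial_\theta$, $\mathrm{Re}\,z$, $\mathrm{Im}\,z$. Consequently,
\begin{equation}\label{span}
\text{at each point, $V_1,\dots,V_n$ lie in the span of the admissible $V_T$.}
\end{equation}

For an admissible $T$, let $\Omega_T\subset P^{\sm}$, $H_T$ and $\alpha_T$ be the pullbacks of $\Omega$, $H$ and $\alpha$. On $\Omega_T$, and on $\Omega_T\times\bb{C}$, the field $\omega V_T$ generates an action $R_t$ of $\bb{R}/\bb{Z}$, and
\begin{equation}\label{circle}
h_T=R_{\alpha_T}.
\end{equation}
By Lemma \ref{generic} and Proposition \ref{twist}, almost every point of $P$ lies in $\Omega_T$, has irrational $\alpha_T$, and satisfies $d\alpha_T\ne0$.

\begin{prop}\label{ergodic}
The ergodic components of $\Gamma$ on $(P,\mu)$ are finitely many sets $Y$, each a union of components of $P^\circ$. The action on each $(Y\times\bb{C},\lambda)$ is ergodic. If $\ell$ is nondegenerate, there is either one $Y$, or there are two which are exchanged by complex conjugation.
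\end{prop}
\begin{proof}
Let $f$ be a bounded measurable invariant function on $\Pol$. By (\ref{circle}) it is almost everywhere constant on almost every orbit of $V_T$. Thus it is invariant under the flow, and $V_Tf=0$ on $P^{\sm}\times\bb{C}$ in the sense of distributions. By (\ref{span}), $V_if=0$ for all $i$.

The velocity of $p_{i+1}$ under $\sum t_jV_j$ is
\[
\sqrt{-1}\,\bigl(t_i(z_{i+1}\wedge z_{i+2})\,z_i-t_{i-1}(z_{i-1}\wedge z_i)\,z_{i+1}\bigr).
\]
Over $P^\circ$ it vanishes only if $t_i=t_{i-1}=0$. So $V_1,\dots,V_n$ form a frame of the $n$-dimensional manifold $P^\circ\times\bb{C}$, and $f$ is constant on each of its components. The first two assertions follow.

Let $\ell$ be nondegenerate. The $\partial_{\theta_i}$-component of $V_i$ is $z_{i+1}\wedge z_{i+2}$. Hence, where at most one consecutive pair is parallel, suitable $n-2$ of the $V_i$ form a triangular basis of the tangent space of $P$. The set where two given consecutive pairs are parallel has codimension two in $P$. Indeed, $0$ is a regular value of $\Sigma$ on the corresponding subtori of $\bb{T}$, since a critical point would give a vanishing signed sum of the $\ell_i$. Therefore $f$ is constant on each component of $P$. By \cite{KM,LW}, the space $P$ is connected or consists of two components which are mirror images.
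\end{proof}

Let $G\subset P^{\sm}$ be the set of points $z$ such that the tangent space at $z$ is spanned by those $V_T(z)$ for which $z\in\Omega_T$ and $d\alpha_T(z)\ne0$. It is open and invariant under rotations, and we have just seen that it has full measure. Let $S^*P^{\sm}$ be the bundle of rays in the cotangent bundle.

\begin{lem}\label{shear}
A finite $\Gamma$-invariant measure on $S^*P^{\sm}$ gives no mass to the part over $G$.
\end{lem}
\begin{proof}
Let $\xi\ne0$ be a covector at $z\in G$. Choose $T$ with $d\alpha_T(z)\ne0$ and $\xi(U)\ne0$, where $U=\omega V_T$. Differentiating (\ref{circle}) and using $d\alpha_T(U)=0$, we find that the image of $\xi$ under $h_T^m$ is
\[
\xi_m=\bigl(\xi-m\,\xi(U)\,d\alpha_T\bigr)\circ(DR_{m\alpha_T(z)})^{-1}.
\]
The derivatives of the maps $R_t$ are bounded along the circle through $z$. So $|\xi_m|\to\infty$ for any Riemannian metric, while $\xi_m(U)=\xi(U)$. The continuous function $|\xi(U)|/|\xi|$ is thus positive at the ray of $\xi$ and tends to zero along its orbit. No point over $G$ is therefore recurrent for all the $h_T$, and the lemma follows from Poincar\'e recurrence.
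\end{proof}

\section{Strong ergodicity and Brownian motion}\label{brown}

\noindent\textbf{Almost invariant functions.}
A sequence $f_j$ in $L^2(P,\mu)$ is \emph{almost invariant} if $\|f_j\circ\sigma_i-f_j\|_2\to0$ for all $i$.

We use the defect measures of G\'erard and Tartar \cite{gerard,tartar}. Suppose that $f_j\to0$ weakly in $L^2$. After passing to a subsequence, there is a positive Radon measure $\nu$ on $S^*P^{\sm}$ such that
\[
(Af_j,f_j)\longrightarrow\int a\,d\nu
\]
for every classical pseudodifferential operator $A$ of order zero with compactly supported kernel and principal symbol $a$. Taking multiplication operators, we see that the projection of $\nu$ to $P^{\sm}$ is the vague limit of $|f_j|^2\mu$.

If $f_j$ is almost invariant, then $\nu$ is $\Gamma$-invariant. Indeed, replacing $f_j$ by $f_j\circ\sigma_i$ does not change the limit above. It amounts to conjugating $A$ by $\sigma_i$, which composes $a$ with the cotangent lift of $\sigma_i$.

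\begin{prop}(strong ergodicity)\label{strong}
A uniformly bounded almost invariant sequence has a subsequence which converges in $L^2(P,\mu)$ to an invariant function.
\end{prop}
\begin{proof}
A weak limit of the sequence is bounded and invariant. Subtracting it, we may assume that $f_j\to0$ weakly and $|f_j|\le C$. The defect measure $\nu$ is invariant, and its projection is at most $C^2\mu$. So $\nu$ is finite and is carried by the part over $G$. By Lemma \ref{shear}, $\nu=0$. Hence $f_j\to0$ in $L^2$ on compact subsets of $P^{\sm}$. Since $|f_j|\le C$ and $\mu$ is finite, $f_j\to0$ in $L^2(P,\mu)$.
\end{proof}

\begin{cor}\label{closed}
Let $Y$ be an ergodic component, and let $f_j$ be real measurable functions on $Y$. Suppose that $f_j\circ\sigma_i-f_j$ converges in measure to $u_i$ for each $i$. Then there is a measurable $f$ with $u_i=f\circ\sigma_i-f$ for all $i$.
\end{cor}
\begin{proof}
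The space of measurable functions modulo constants is complete for convergence in measure. So it suffices to show that $f_j$ is a Cauchy sequence in this space. Take any sequences $j(m),j'(m)\to\infty$, and let $v_m$ be $f_{j(m)}-f_{j'(m)}$ minus a median of this function. Then $v_m\circ\sigma_i-v_m\to0$ in measure. Thus $\arctan v_m$, extended by zero to $P$, is uniformly bounded and almost invariant. By Proposition \ref{strong}, every subsequence has a further subsequence converging on $Y$ to a constant. This constant is $0$ because $0$ is a median. Hence $v_m\to0$ in measure.
\end{proof}

\medskip
\noindent\textbf{The diffusion constant.}
We recall the invariance principle for reversible chains, with the covariance written in variational form.

\begin{prop}(\cite{KV}, \cite[Section 2]{DFGW})\label{dfgw}
Let $(\xi_N)$ be a stationary, reversible and ergodic Markov chain. Let $c$ be a bounded $\bb{R}^2$-valued function with $c(\xi,\xi')=-c(\xi',\xi)$. Then the process $N^{-1/2}\sum_{j<Nt}c(\xi_j,\xi_{j+1})$ converges to the Brownian motion with covariance form
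\[
A(e)=\inf_{f\in L^2}\ \bb{E}\bigl(\langle e,c(\xi_0,\xi_1)\rangle+f(\xi_1)-f(\xi_0)\bigr)^2,\qquad e\in\bb{R}^2.
\]
More precisely, its conditional law given $\xi_0$ converges weakly, in probability.
\end{prop}

We apply this to the chain of edge vectors on an ergodic component $Y$, with the normalized measure $\mu_Y$. The chain is reversible because the $\sigma_i$ are involutions which preserve $\mu$. For $z\in P^\circ$ the points $\sigma_iz$ are distinct, so we can define $c(z,\sigma_iz)=c_i(z)$. The sums in the proposition are then the displacements $b_N-b_0$, and
\begin{equation}\label{var}
A_Y(e)=\inf_{f\in L^2(Y)}\ \sum_iq_i\int_Y\bigl(\langle e,c_i\rangle+f\circ\sigma_i-f\bigr)^2d\mu_Y .
\end{equation}

\begin{prop}\label{positive}
We have $A_Y(e)=D_Y|e|^2$ with $D_Y>0$.
\end{prop}
\begin{proof}
Rotations preserve $Y$ and $\mu$ and commute with the foldings. So $A_Y$ is invariant under rotations and has the form $D_Y|e|^2$. Suppose that $D_Y=0$, and fix $e\ne0$. We apply Corollary \ref{closed} to a minimizing sequence in (\ref{var}). This gives a measurable $f$ with
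\[
\langle e,c_i\rangle+f\circ\sigma_i-f=0\qquad(i=1,\dots,n).
\]
Then $\langle e,b\rangle+f(z)$ is a $\Gamma$-invariant function on $Y\times\bb{C}$ which is not almost everywhere constant. This contradicts Proposition \ref{ergodic}.
\end{proof}

The next lemma is the usual capacity argument for recurrence in dimension two. We write $Mf=\sum q_i\,f\circ\sigma_i$ for the Markov operator.

\begin{lem}\label{rec}
Let $B\subset Y\times\bb{C}$ have positive measure. Starting from almost any point of $Y\times\bb{C}$, the folded polygon almost surely visits $B$ infinitely often.
\end{lem}
\begin{proof}
Let $v-1$ be the probability of ever visiting $B$, as a function of the starting point. Then $1\le v\le2$, $Mv\le v$, and $v=2$ on $B$. Let $\chi$ be the function of $b$ which equals $1$ for $|b|\le R$, equals $0$ for $|b|\ge R^2$, and equals $2-\log|b|/\log R$ in between. We denote composition with $\sigma_i$ by the subscript $i$. Then
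\begin{align*}
0\le2\int(v-Mv)\frac{\chi^2}{v}\,d\lambda
&=\sum q_i\int(v_i-v)\Bigl(\frac{\chi_i^2}{v_i}-\frac{\chi^2}{v}\Bigr)d\lambda\\
&=\sum q_i\int\Bigl((\chi_i-\chi)^2-vv_i\Bigl(\frac{\chi_i}{v_i}-\frac{\chi}{v}\Bigr)^2\Bigr)d\lambda .
\end{align*}
Since $\mu$ is finite and $c_i$ is bounded, $\int(\chi_i-\chi)^2d\lambda=O(1/\log R)$. Letting $R\to\infty$, we get $v_i=v$ almost everywhere. By Proposition \ref{ergodic}, $v=2$ almost everywhere. As $\Gamma$ is countable and preserves null sets, the Markov property gives infinitely many visits.
\end{proof}

We can now put the pieces together.

\begin{thm}\label{main}
Let $n\ge5$ and suppose that the $\ell_i$ are not all equal. Put $D(z)=D_Y>0$ for $z\in Y$. This function has finitely many values, and it is constant if $\ell$ is nondegenerate.
\begin{enumerate}
\item If the law of the initial edge vectors $z$ is absolutely continuous with respect to $\mu$, then $(b_{\lfloor Nt\rfloor}-b_0)/\sqrt{ND(z)}$ converges in law to the standard planar Brownian motion.
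\item For $\lambda$-almost every initial polygon $p$, almost surely, the folded polygon visits infinitely often every neighbourhood of every rotated and translated copy of $p$.
\end{enumerate}
\end{thm}
\begin{proof}
Complex conjugation commutes with the foldings, so $D_Y=D_{\overline Y}$. The assertions on $D$ thus follow from Propositions \ref{ergodic} and \ref{positive}.

(1): By Proposition \ref{dfgw}, the conditional law given $z$ converges in $\mu$-measure. We integrate against the initial density and use dominated convergence.

(2): The set $Y\times\bb{C}$ is open in $\Pol$ and invariant under rotations and translations. We apply Lemma \ref{rec} to a countable basis of its topology.
\end{proof}

\section{An application to generic pentagons}

In Proposition \ref{strong} the uniform bound prevented the defect measure from concentrating outside $G$. For generic pentagons we can do without it. We first need to know that the twist does not vanish on periodic levels. For this we use Darboux's elliptic curve.

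\begin{lem}\label{sard}
For almost every $(a,b,c)$, there is no point of $\Omega$ at which $\alpha$ is rational and $\alpha'=0$.
\end{lem}
\begin{proof}
We may take $a,b,c$ pairwise distinct. Put $d=\sqrt H$. Locally $\alpha$, $\tau$ and $\omega$ are analytic functions of $(a,b,c,d)$. We will show that the differential of $\alpha$ in these four variables never vanishes. Then each set $\{\alpha=r\}$ with $r$ rational is a smooth hypersurface. Its points with $\alpha'=0$ are the critical points of its projection to $(a,b,c)$, and Sard's theorem finishes the proof.

On a closed orbit consider the functions
\[
u=|z_1+z_2|^2,\quad v=|z_2+z_3|^2,\quad w=4(z_1\wedge z_2)\bigl((z_1+z_2)\wedge z_3\bigr).
\]
By (\ref{V}), the time form of the flow is $dt=2\,du/w$. Heron's formula gives
\begin{equation}\label{E}
w^2=\bigl((u-a^2-b^2)^2-4a^2b^2\bigr)\bigl((u-c^2-d^2)^2-4c^2d^2\bigr).
\end{equation}
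Decomposing $z_2$ and $z_3$ along and across $z_1+z_2$, we get
\[
v=b^2+c^2+\frac{(u+b^2-a^2)(d^2-c^2-u)+w}{2u}.
\]
On a dense open set of parameters we have $c\ne d$, and (\ref{E}) defines a smooth curve $E$ of genus one. Let $\infty_\pm$ be its points at infinity, where $w\sim\pm u^2$. The polar divisor of $u$ is $\infty_++\infty_-$. That of $v$ is $O+\infty_-$, where
\[
O=\bigl(0,\ (a^2-b^2)(c^2-d^2)\bigr).
\]
The involutions $s_{12}$ and $s_{23}$ reverse $dt$ and preserve $u$ and $v$ respectively. So they induce the covering involutions of these two functions on $E$, and $g$ induces the translation by $O-\infty_+$. Hence $\omega$ is a period of $2\,du/w$, and
\[
\tau\equiv k\int_{\infty_+}^{O}\frac{2\,du}{w}\qquad\text{modulo periods}.
\]

Now consider the vector field
\[
W=(c^2-d^2)(a\partial_a-b\partial_b)+(a^2-b^2)(c\partial_c-d\partial_d).
\]
It preserves $ab$, $cd$ and $a^2+b^2-c^2-d^2$. In the coordinate $u-a^2-b^2$ the equation (\ref{E}) is therefore constant along $W$, while $O$ moves with velocity $-2(a^2-b^2)(c^2-d^2)$. It follows that $W\omega=0$ and $W\tau=-4k$. By continuity, $W\alpha=-4k/\omega\ne0$ everywhere.
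\end{proof}

Let $n=5$. We call $\ell$ \emph{generic} if $\ell_1,\dots,\ell_5$ are algebraically independent over $\bb{Q}$ and Lemma \ref{sard} holds for the five consecutive triples. Almost every $\ell$ is generic. Then $P=P^{\sm}$ is compact, and the admissible triples are the five consecutive ones. The function $H_T$ is the squared length of the sum of the two edges outside $T$. It never vanishes, and $dH_T\ne0$ at every point of $\Omega_T$ where these two edges are not parallel.

\begin{prop}\label{nomeasure}
For generic $\ell$ there is no $\Gamma$-invariant probability measure on $S^*P$.
\end{prop}
\begin{proof}
We begin with a criterion for $z\in G$. Suppose that no consecutive pair other than $(z_5,z_1)$ is parallel, that $z_5,z_1,z_3$ are not all parallel, and that $z\in\Omega_T$ and $\alpha_T'\ne0$ for the four triples $T\ne(2,3,4)$. Then $d\alpha_T\ne0$ for these triples. If $z_5$ and $z_1$ are not parallel, $V_{345},V_{451},V_{512}$ are independent by (\ref{V}). If they are parallel, $V_{123},V_{345},V_{512}$ are independent. So $z\in G$. The same holds after a cyclic relabelling.

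Let $C_T$ be the countable set consisting of the critical values of $H$ on $S$, the levels on which $\alpha'$ vanishes somewhere, and the two values of $H_T$ at which the edges outside $T$ are parallel. By the criterion, a point outside $G$ either has three parallel edges, or has $H_T\in C_T$ for two triples $T$. Three parallel edges, or two prescribed diagonals, determine a pentagon up to rotation and finitely many choices. Hence $P-G$ is countable modulo rotations.

Suppose that an invariant probability measure exists. By Lemma \ref{shear}, its image in the quotient of $P$ by rotations is carried by this countable set. So it has an atom, and the orbit of the atom is finite and lies outside $G$. Let $z$ represent any point of this orbit.

For each $T$ the corresponding chain is a periodic point of $g$. It does not lie on a separatrix. Otherwise a power of $g$, which commutes with the flow, would fix the separatrix pointwise. But at a saddle $Dg$ preserves an indefinite quadratic form and $\kappa\ne0,1$ by (\ref{kappa}), so its eigenvalues are real and different from $\pm1$. Thus the chain is either flat, or lies in $\Omega$ with $\alpha$ rational and hence $\alpha'\ne0$. If $z$ had at most one pair of parallel edges, the criterion would give $z\in G$. So its edges have at most three directions. They have exactly three, because no signed sum of some of the $\ell_i$ vanishes.

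Adding up the parallel edges of $z$, we get a nondegenerate triangle. Its sides $L_1,L_2,L_3$ are signed sums of the $\ell_i$ over a partition of $\{1,\dots,5\}$. These three linear forms, up to sign, determine $z$ up to an orthogonal transformation. By Heron's formula, every nonzero $z_i\wedge z_j$ lies in $\bb{Q}(\ell)^\times\sqrt\Delta$, where
\[
\Delta=(L_1+L_2+L_3)(-L_1+L_2+L_3)(L_1-L_2+L_3)(L_1+L_2-L_3).
\]

We choose a nonparallel consecutive pair $(z_i,z_{i+1})$ such that the other three edges are not all parallel. This is possible: if the nonparallel pair $(z_4,z_5)$ fails, then $(z_3,z_4)$ will do. The point $z'=\sigma_iz$ has the same description, with a polynomial $\Delta'$, and $z_i'\wedge z_{i+1}'=-z_i\wedge z_{i+1}$. So $\Delta'/\Delta$ is a square in the rational function field $\bb{Q}(\ell)$. By unique factorization, $\Delta$ and $\Delta'$ have the same linear factors. Their span determines the forms $\pm L_m$, because these have disjoint supports. Hence $z'$ is the image of $z$ under an orthogonal transformation. It changes the sign of $z_i\wedge z_{i+1}$, but it fixes the other three edges, which span the plane. This is a contradiction.
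\end{proof}

\begin{thm}\label{gap}
Let $n=5$ and let $\ell$ be generic.
\begin{enumerate}
\item There is $\delta>0$ such that $(f-Mf,f)\ge\delta\|f\|_2^2$ for every $f\in L^2(P,\mu)$ orthogonal to the invariant functions.
\item For $\mu$-almost every fixed initial $z$, the process $(b_{\lfloor Nt\rfloor}-b_0)/\sqrt{ND}$ converges in law to the standard planar Brownian motion.
\end{enumerate}
\end{thm}
\begin{proof}
(1): Otherwise there is an almost invariant sequence of unit vectors orthogonal to the invariant functions. Its weak limits are invariant, hence zero. Since $P$ is compact, its defect measure is an invariant probability measure on $S^*P$. This contradicts Proposition \ref{nomeasure}.

(2): We use the martingale method of Gordin and Lif\v{s}ic \cite{GL}. The function $F=\sum q_ic_i$ has mean zero on each $Y$, since $c_i\circ\sigma_i=-c_i$. By (1) there is $f\in L^2(Y;\bb{C})$ with $f-Mf=F$. Let $z^{(N)}$ be the edge vectors after $N$ steps. Then $b_N+f(z^{(N)})$ is a martingale, and its increments are square integrable when $z$ has law $\mu_Y$.

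The conditional covariances and the conditional truncated second moments of these increments are integrable functions of $z^{(N)}$. We apply the ergodic theorem to them. For almost every $z$, almost surely, the averaged covariances converge to a constant and the Lindeberg condition holds. So the martingale invariance principle \cite[Chapter 4]{HH} gives a Brownian limit for almost every $z$. Its covariance is $D$ times the identity, by comparison with Theorem \ref{main}, once we know that the term $f(z^{(N)})$ is negligible. For this, note that $\sum_N\mu_Y(|f|>\varepsilon\sqrt N)<\infty$ for every $\varepsilon>0$. By the Borel--Cantelli lemma, $f(z^{(N)})=o(\sqrt N)$ almost surely for almost every $z$.
\end{proof}

\end{document}
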